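\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Example}[Thm]{Example}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\op}{\operatorname}

\begin{document}

\title[Volume entropy of collapsing spaces]{A sharp bound for the volume entropy of collapsing spaces with a lower Ricci curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M_i$ be closed $n$-manifolds with $\op{Ric}\ge-(n-1)$, all of whose pointed Gromov-Hausdorff limits have dimension at most $k\ge1$. We prove that their volume entropies satisfy
$\limsup h(M_i)^2\le(n-1)\big(k-1+\frac{n-k}4\big)$.
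No diameter bound is assumed. For $k=2$ and every odd $k$, equality is attained in infinitely many dimensions by torus bundles over hyperbolic manifolds. It follows that entropy at least $n-\frac{11}8$ forces a unit ball of definite volume. Under a diameter bound, the exact threshold for collapsing is $\sqrt{(n-1)(n-2)}$. The inequality holds for $\RCD(-K,N)$-spaces, with a right-hand side independent of $N$.
\end{abstract}

\maketitle

\section{Introduction}

The volume entropy of a closed Riemannian manifold $M$ is
$$h(M)=\lim_{R\to\infty}\frac{\ln\op{vol}B_R(\tilde x)}R,$$
where the balls are taken in the universal cover. If $M$ has dimension $n$ and $\op{Ric}\ge-(n-1)$, then $h(M)\le n-1$. Ledrappier-Wang \cite{LW} showed that equality characterizes hyperbolic manifolds. Chen-Rong-Xu \cite{CRX} proved stability: if $\op{diam}M\le D$ and $h(M)\ge n-1-\epsilon(n,D)$, then $M$ is diffeomorphic and close to a hyperbolic manifold. For $\RCD$-spaces, rigidity is due to Connell et al.\ \cite{CDNPSW} and stability to Chen-Xu \cite{CX}.

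A central step in \cite{CRX}, and the main point of \cite{CX}, is to rule out collapsing. Ledrappier and Wang had asked whether manifolds of almost maximal entropy can collapse (see \cite[Remark 0.8]{CRX}). The known answer needs a diameter bound, and it applies only within an ineffective distance $\epsilon(n,D)$ of the maximum. Without the diameter bound, the stability theorem is false \cite{GT,SS}.

In this paper we ask how much entropy can survive a collapse to a given dimension. We write $\dim$ for the essential dimension of an $\RCD$-space, recalled in \S2.1. For a manifold it is the usual dimension.

\begin{Thm}\label{main}
Let $K>0$, $N<\infty$, and let $1\le k\le n$ be integers. Let $X_i$ be compact $\RCD(-K,N)$-spaces with $\dim X_i\le n$. Assume that every pointed Gromov-Hausdorff limit of a subsequence, with any choice of base points, has dimension at most $k$. Then
\begin{equation}\label{ineq}
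\limsup_{i\to\infty}h(X_i)^2\le K\Big(k-1+\frac{n-k}4\Big).
\end{equation}
If the diameters are bounded and $n-k$ is odd, then $\frac{n-k}4$ can be replaced by $\frac{n-k}4-\frac1{4(n-k)}$.
\end{Thm}

Thus a collapsed direction counts for at most a quarter of a surviving one. If $k=2$ or $k$ is odd, and $2^k$ divides $n-k$, then equality in \eqref{ineq} is attained by closed $n$-manifolds with bounded curvature and diameter. They are torus bundles over hyperbolic $k$-manifolds, built from the spin representation (Example \ref{spin}).

The case $k=n-1$ answers the question of Ledrappier and Wang with no diameter bound and with an explicit gap. When the diameter is bounded, it gives the optimal gap.

\begin{Thm}\label{noncollapse}
Let $M$ be a closed $n$-manifold with $\op{Ric}\ge-(n-1)$, $n\ge3$, and let $\epsilon>0$.

{\rm(1)} If $h(M)\ge\sqrt{(n-1)(n-\frac74)}+\epsilon$, then $\op{vol}B_1(x)\ge v(n,\epsilon)>0$ for some $x\in M$. In particular, $h(M)\ge n-\frac{11}8$ implies $\op{vol}M\ge v(n)$.

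{\rm(2)} If $h(M)\ge\sqrt{(n-1)(n-2)}+\epsilon$ and $\op{diam}M\le D$, then $\op{vol}M\ge v(n,\epsilon,D)>0$. This fails for $\epsilon=0$ and large $D$.
\end{Thm}

By Anderson's theorem \cite{An}, the manifolds in (2) have only finitely many fundamental groups. Taking instead a constant sequence and $k=n$, we can replace $N$ by the essential dimension in the bound $h^2\le K(N-1)$ of \cite{CDNPSW}.

\begin{Cor}
A compact $\RCD(-K,N)$-space of essential dimension $n\ge1$ satisfies $h^2\le K(n-1)$.
\end{Cor}

We do not determine the best constant for every pair $(n,k)$. In particular, we do not know whether $\frac74$ can be replaced by $2$ in Theorem \ref{noncollapse}(1).

Let us describe the proof. In \cite{CRX,CX}, almost maximal entropy forces the universal covers to converge to a hyperbolic space, and the limit $G$ of the deck groups is then studied by hyperbolic geometry. Here the limit $Y$ of the universal covers is an arbitrary $\RCD$-space, and $G$ need not be cocompact.

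The constant in \eqref{ineq} can be guessed from Ruelle's inequality \cite{Ru}. Along a long minimizing geodesic in a torus bundle, let $\chi_1,\dots,\chi_{k-1}$ be the horizontal expansion rates and $\lambda_1,\dots,\lambda_{n-k}$ the vertical ones. The Riccati equation gives $\sum\chi_j^2+\sum\lambda_j^2\le K$. The volume of the fibers cannot grow forever, so $\sum\lambda_j=0$. The entropy should then be at most $\sum\chi_j+\frac12\sum|\lambda_j|$, and the Cauchy-Schwarz inequality gives \eqref{ineq}.

Three steps make this rigorous. The first and main one is a sharp integrated Riccati inequality on $Y$ (Theorem \ref{jac}), which involves only the essential dimension. We obtain it by differentiating the mutual information of heat kernels that move along geodesics. Heat flow was used along geodesics by Colding-Naber \cite{CN} and Deng \cite{De}, and to propagate Laplacian bounds by Mondino-Semola \cite{MS}. The new point here is to keep the exact constant after collapsing. The second step counts points along the orbits of the nilpotent group $G_0$, in the spirit of Bowen's computation for automorphisms \cite{Bo}. The third replaces the diameter bound by the stationarity of a long random geodesic.

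\section{Preliminaries}

After rescaling and increasing $N$, we assume $K=1$ and $N>n$. Throughout, $(Y,d,\nu)$ is an $\RCD(-1,N)$-space. The letter $C$ denotes constants depending only on $N$, and $C(L)$ may also depend on $L$. By the Bishop-Gromov inequality, for $r\ge1$ we have $\nu(B_r(y))\le e^{Cr}\nu(B_{1/2}(y))$, and a $1$-separated subset of $\bar B_r(y)$ has at most $e^{Cr}$ points.

\subsection{Essential dimension}

\begin{Thm}[\cite{MN,BS,AHT,GP,Ch,Ki}]\label{structure}
There is an integer $m=\dim Y\le N$ such that at a.e.\ $y$ the density $\theta(y)=\lim_{r\to0}\nu(B_r(y))/\mathcal L^m(B_r(0))$ exists in $(0,\infty)$, and
$$(Y,r^{-1}d,\theta(y)^{-1}r^{-m}\nu,y)\to(\R^m,|\cdot|,\mathcal L^m,0)\qquad(r\to0).$$
The tangent module has rank $m$. If $f$ is Lipschitz, then at a.e.\ $y$ every limit of $(f-f(y))/r$ is linear with slope $|\nabla f|(y)$. The number $\dim Y$ is lower semicontinuous under pointed Gromov-Hausdorff convergence.
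\end{Thm}

We call $y$ \emph{regular} if it has the two properties in the first sentence.

\subsection{Heat kernel}
Let $P_t$ be the heat flow, $p=p_t(y,\cdot)$ its kernel and $V=\nu(B_{\sqrt t}(y))$. For $t\le1$, Jiang-Li-Zhang \cite{JLZ} give
\begin{equation}\label{gauss}
p\ge\frac1{CV}e^{-d(y,\cdot)^2/(3.5t)},\qquad p+\sqrt t\,|\nabla p|+t|\Delta p|\le\frac CVe^{-d(y,\cdot)^2/(4.5t)}.
\end{equation}
Consequently
\begin{equation}\label{moments}
\Big|\int p\ln p\,d\nu+\ln V\Big|\le C,\qquad\int|\nabla\ln p|^3p\,d\nu\le Ct^{-3/2}.
\end{equation}
By Savar\'e \cite{Sa}, for Lipschitz $f$ of compact support,
\begin{equation}\label{BE}
\op{lip}P_tf\le e^tP_t|\nabla f|\quad\text{everywhere}.
\end{equation}
If $\rho$ is a bounded probability density of compact support, then as $t\to0$,
\begin{equation}\label{fisher}
\int P_t\rho\ln P_t\rho\,d\nu\to\int\rho\ln\rho\,d\nu,\qquad t\int\frac{|\nabla P_t\rho|^2}{P_t\rho}\,d\nu\to0.
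\end{equation}
Indeed, the last integral is the rate of entropy dissipation, so it is integrable in $t$, and its product with $e^{-2t}$ is non-increasing \cite{AGS}.

Heat kernels converge locally uniformly under pointed measured Gromov-Hausdorff convergence \cite{AHT}. Functions that converge locally uniformly, with locally uniformly bounded gradients and Laplacians, converge strongly in $W^{1,2}_{\rm loc}$ \cite{AH}.

\subsection{Transport rays}
Let $u$ be $1$-Lipschitz. A \emph{ray} of $u$ is a non-constant unit speed curve with $u(\gamma_s)-u(\gamma_{s'})=s-s'$. Geodesics do not branch \cite{De}, so an interior point $x$ of a ray lies on a unique maximal ray. Let $\Phi_s(x)$ be its translate by $s$ along that ray, where defined.

By Cavalletti-Mondino \cite{CM}, the end points of maximal rays form a null set. On the union of the rays, $\nu$ disintegrates into measures whose densities $\varrho$ are positive in the interior of each ray and satisfy the one-dimensional $\mathsf{MCP}(-1,N)$ condition. Hence $\Phi_s$ is injective on interior points, with Jacobian $\mathcal J_s(x)=\varrho(\Phi_sx)/\varrho(x)$ with respect to $\nu$. Moreover,
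\begin{equation}\label{mcp}
\mathcal J_s(x)\ge e^{-C|s|}
\end{equation}
if the ray continues for one more unit beyond $\Phi_s(x)$ in the direction of motion.

\subsection{Equivariant Gromov-Hausdorff convergence}
A compact $\RCD(-1,N)$-space has a universal cover, which is again $\RCD(-1,N)$ \cite{MW}. Consider all such covers with their deck groups and a base point $y$, normalized by $\nu(B_1(y))=1$. Let $\mathcal M$ be the closure of this class in the pointed equivariant measured Gromov-Hausdorff topology. It is compact and metrizable, and quotient spaces converge along convergent sequences \cite{FY}. We write its elements as $(Y,G,y)$.

Here $G$ is a closed group of measure preserving isometries. By \cite{GS,So}, it is a Lie group, and the fixed set of each $g\ne e$ is null.

\begin{Thm}[Generalized Margulis lemma \cite{KW,DSZZ}]
There is $\epsilon(N)>0$ such that, on the universal cover of an $\RCD(-1,N)$-space, the deck transformations moving a given point by less than $\epsilon(N)$ generate a group with a nilpotent subgroup of step at most $N$ and index at most $C$.
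\end{Thm}

It follows that the identity component $G_0$ is nilpotent. Indeed, the limit of these nilpotent subgroups contains the $C!$-th power of every small element of $G$, hence a neighborhood of $e$.

Write $|\cdot|$ for a left Haar measure on $G$, and put
$$w(y)=|\{g\in G:d(gy,y)<1\}|.$$
The set $\{g:d(gy,y)\le1\}$ moves $x$ by at most $2d(x,y)+1$. So it is covered by $e^{C(1+d(x,y))}$ left translates of $\{g:d(gx,x)<1\}$. In particular,
\begin{equation}\label{w}
w(y)\le e^{C(1+d(x,y))}w(x).
\end{equation}
The same covering shows that, along a convergent sequence in $\mathcal M$, suitably normalized Haar measures converge to a Haar measure. It also shows that the ratios $w(y)/w(x)$ pass to the limit up to a factor $C$. If $G$ is a deck group, then $w$ is $G$-invariant, so
\begin{equation}\label{osc}
\op{osc}\ln w\le C(1+\op{diam}(Y/G)).
\end{equation}

\section{Proofs of the main results}

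\subsection{Examples of equality}

\begin{Example}\label{product}
Let $M'$ be a closed $(n-1)$-manifold of constant curvature $-\frac{n-1}{n-2}$. Its product with a circle of any length has $\op{Ric}\ge-(n-1)$ and $h=\sqrt{(n-1)(n-2)}$.
\end{Example}

\begin{Example}\label{spin}
This is a real analogue of Kuga's families of abelian varieties. Let $k=2$ or $k$ be odd. Then $\op{Spin}(k,1)$ has an anisotropic $\mathbb Q$-form. For $k=2$, use the quadratic form $x^2+y^2-3z^2$. For odd $k$, use a skew-Hermitian form of rank $\frac{k+1}2$ and real signature $(k,1)$ over an indefinite quaternion division algebra over $\mathbb Q$. It is anisotropic, since an isotropic vector would give a totally isotropic plane in $\R^{k,1}$.

The action by left multiplication on the even Clifford algebra, which has dimension $2^k$, is defined over $\mathbb Q$ \cite{KMRT}. Let $W$ be a sum of copies of this representation and $q=\dim W$. By the Godement criterion \cite{Mo}, some torsion-free cocompact lattice $\Gamma\subset\op{Spin}_0(k,1)$ preserves a lattice $\mathcal O\subset W$.

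Give $W$ the inner product $Q_o$ in which the Clifford monomials are orthonormal. It is $\op{Spin}(k)$-invariant, so it extends to an equivariant family $Q_x$, $x\in\mathbb H^k$. Translation by $s$ along a geodesic through $o$ acts on $W$ as $\exp(\frac s2e_0v)$, where $e_0v$ is a symmetric traceless involution. Hence along every unit speed geodesic, $Q=e^sI_{q/2}\oplus e^{-s}I_{q/2}$ in a suitable basis.

Equip $\mathbb H^k\times W$ with the metric $g_{\mathbb H^k}+Q_x$. Since $\det Q$ is constant, the Ricci tensor has vanishing mixed terms, and its horizontal and vertical parts are
$$\op{Ric}_{\mathbb H^k}-\tfrac14\op{tr}(Q^{-1}dQ\,Q^{-1}dQ)=-\big(k-1+\tfrac q4\big)g_{\mathbb H^k},$$
$$-\tfrac12\Big(\Delta Q-\sum_a\partial_aQ\,Q^{-1}\partial_aQ\Big)=0.$$
So $\op{Ric}\ge-K$ with $K=k-1+\frac q4$.

Over a point $x$ at distance $s\le R$ from $o$, the ball $B_{R+2}((o,0))$ contains the sum of the unit balls of $Q_o$ and $Q_x$. This sum has volume at least $ce^{qs/4}$. Therefore $h\ge k-1+\frac q4$. The quotients by $j^{-1}\mathcal O\rtimes\Gamma$ collapse to $\mathbb H^k/\Gamma$ as $j\to\infty$, and they give equality in \eqref{ineq} with $n=k+q$.
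\end{Example}

\subsection{Orbits through typical points}
Until \S3.6 we fix $(Y,G)$ from $\mathcal M$. Put $m=\dim Y$ and $q=\dim G_0$, and let $\g$ be the Lie algebra of $G_0$. As $G_0$ is connected and nilpotent, all its compact subgroups lie in a central torus $\mathbb T$, and $G_0/\mathbb T$ is simply connected.

Let $Y^*$ be the set of regular points $y$, with trivial stabilizer in $G_0$, for which there is a Euclidean norm $|\cdot|_y$ on $\g$ with the following property. Every sequence $r\to0$ has a subsequence along which, in the blow-up at $y$, the maps $\exp(r\xi)$ converge to the translations by $\tau\xi$, locally uniformly in $\xi$, where $\tau:(\g,|\cdot|_y)\to\R^m$ is a linear isometric embedding.

The set $Y^*$ is $G$-invariant, and $|\op{Ad}_g\xi|_{gy}=|\xi|_y$. For $y\in Y^*$ we have $d(\exp(\xi)y,y)=|\xi|_y+o(|\xi|_y)$. By subadditivity,
\begin{equation}\label{disp}
d(\exp(\xi)y,y)\le|\xi|_y\quad\text{for all }\xi\in\g.
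\end{equation}

Statements related to the next lemma appear in \cite{GKMS,CNS}, under a Lipschitz assumption on the action.

\begin{Lem}\label{orbit}
The set $Y^*$ has full measure, and $m-q\le\dim(Y/G)$.
\end{Lem}

\begin{proof}
A non-trivial stabilizer in $G_0$ contains one of the countably many non-trivial torsion elements of $\mathbb T$. So a.e.\ stabilizer is trivial.

We use G\aa rding's smoothing. For Lipschitz $f$ of compact support and $\psi\in C_c^\infty(G_0)$, let $f_\psi(z)=\int\psi(g)f(gz)\,dg$. These Lipschitz functions span a dense subspace of $W^{1,2}$. Differentiating $\psi$ gives
$$f_\psi(\exp(\xi)z)=f_\psi(z)+(\xi f_\psi)(z)+O(|\xi|^2)$$
uniformly in $z$, where $\xi f_\psi$ is continuous in $z$ and linear in $\xi$.

Apply Theorem \ref{structure} to a countable dense $\mathbb Q$-subspace of their span. At a.e.\ $y$ we obtain a map $F:Y\to\R^m$, with components in the span, all of whose blow-ups at $y$ are linear isometries. In particular $|F(z)-F(y)|=(1+o(1))d(z,y)$ as $z\to y$. For $d(z,y)=O(r)$,
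$$r^{-1}\big(F(\exp(r\xi)z)-F(z)\big)\to(\xi F)(y).$$
This is the required convergence, with $|\xi|_y=|(\xi F)(y)|$. If $|\xi|_y=0$, then $\exp(\R\xi)$ fixes $y$ by subadditivity, so $\xi=0$.

Now let $y\in Y^*$. The stabilizer $G_y$ is compact and meets $G_0$ trivially, so it is finite. By properness, an element moving $y$ by $O(r)$ has the form $\exp(r\xi)g$ with $g\in G_y$ and $\xi$ bounded. Hence a tangent cone of $Y/G$ is a quotient of $\R^{m-q}$ by a finite group. Lower semicontinuity of dimension finishes the proof.
\end{proof}

Fix a basis $e_1,\dots,e_q$ of $\g$ such that the spaces $\g_i=\op{span}(e_i,\dots,e_q)$ satisfy $[\g,\g_i]\subset\g_{i+1}$, and $\g_{q'+1}$ is the Lie algebra of $\mathbb T$ for some $q'$. Normalize the Haar measure so that this basis has volume one. For $y\in Y^*$ put
$$\lambda_i(y)=\ln\min_{\xi\in\g_{i+1}}|e_i+\xi|_y,\qquad\omega=\sum_{i=1}^q\lambda_i,\qquad\Theta=\theta e^\omega.$$
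These functions are $G_0$-invariant, because $G_0$ acts trivially on $\g_i/\g_{i+1}$. Note that $\sum_{j\ge i}\lambda_j(y)=\ln|e_i\wedge\dots\wedge e_q|_y$.

\subsection{A sharp Jacobian inequality}
In the smooth case, $\Theta$ is the density of the quotient measure with respect to the Riemannian volume of $Y/G_0$. The first two terms in the next theorem then form the logarithm of the Riemannian Jacobian on $Y/G_0$.

\begin{Thm}\label{jac}
Let $u$ be a $G_0$-invariant $1$-Lipschitz function, let $\ell>0$, and let $a_1,\dots,a_q\in[-1,1]$. Put $\beta=m-q-1+\sum a_i^2$. For a.e.\ $x$ whose ray $\gamma_s=\Phi_s(x)$ is defined on $[-1,\ell+1]$, we have $\beta\ge0$ and
\begin{equation}\label{jacineq}
\ln\mathcal J_\ell(x)-\ln\frac{\Theta(\gamma_\ell)}{\Theta(x)}+\sum_{i=1}^qa_i\big(\lambda_i(\gamma_\ell)-\lambda_i(x)\big)\le\sqrt\beta\,\ell+C.
\end{equation}
\end{Thm}

\begin{proof}
By the theorems of Lusin and Egorov, it suffices to prove \eqref{jacineq} on average over a compact set $E$ of such points, of positive measure, with the following properties. At $\gamma_0$ and $\gamma_\ell$, the convergence defining $\theta$ is uniform, and $\ln\theta$ and the Euclidean norms $|\cdot|_{\gamma_s}$ range over compact sets. Also, $\ln\mathcal J_\ell$ is bounded on $E$.

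Let $\E$ denote the average over $x\in E$. By \eqref{mcp}, for each $s\in[0,\ell]$ the law of $\gamma_s$ has a bounded density $\rho_s$. In particular $\gamma_s\in Y^*$ for a.e.\ $(x,s)$. Integrals with no measure indicated are over $(Y,\nu)$.

\emph{Step 1: a differential inequality.}
Let $t\le1$ and $p=p_t(\gamma_s,\cdot)$. By \eqref{gauss}, for a.e.\ $s$ the derivative $\dot p=\partial_sp$ exists a.e.\ and has Gaussian decay. By \eqref{BE} and a cut-off argument,
\begin{equation}\label{speed}
\int f\dot p\le e^t\int|\nabla f|\,p
\end{equation}
for all locally Lipschitz $f$ of at most quadratic growth. For vectors $a,b$ with $|a|\le1$, we have $|a+b|^2\le(1+\langle a,b\rangle)^2+|b|^2-\langle a,b\rangle^2$. Treating $|b|\le\frac12$ and $|b|>\frac12$ separately gives
$$|a+b|\le1+\langle a,b\rangle+\tfrac12\big(|b|^2-\langle a,b\rangle^2\big)+8|b|^3.$$
Write $|\nabla\phi|_\perp^2=|\nabla\phi|^2-\langle\nabla u,\nabla\phi\rangle^2$. Taking $f=u+t\phi$ in \eqref{speed} and dividing by $t$, we obtain
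\begin{equation}\label{key}
\int\phi\,\dot p\le\delta_t(s)+e^t\int\Big(\langle\nabla u,\nabla\phi\rangle+\frac t2|\nabla\phi|_\perp^2+8t^2|\nabla\phi|^3\Big)p,
\end{equation}
where $\delta_t(s)=t^{-1}\big(e^t-\frac d{ds}P_tu(\gamma_s)\big)$.

For $s\in[0,\ell]$ we have
$$u(\gamma_{s+1})-\tfrac12\big(1+d(\gamma_{s+1},\cdot)^2\big)\le u\le u(\gamma_{s-1})+\tfrac12\big(1+d(\gamma_{s-1},\cdot)^2\big),$$
with equality at $\gamma_s$. The Laplacian comparison $\Delta d^2\le C(1+d)$ of \cite{Gi} then gives $|P_tu-u|(\gamma_s)\le Ct$. Hence
\begin{equation}\label{deficit}
\int_0^\ell\delta_t(s)\,ds\le\frac{e^t-1}t\,\ell+C.
\end{equation}

\emph{Step 2: the test functions.}
Let $\bar p=\E p=P_t\rho_s$, and put
$$\phi_0=\ln p-\ln\bar p,\qquad I_0(s)=\E\int p\,\phi_0.$$
For $1\le i\le q$, fix a probability measure on $\g_i$ whose density is the square of a function in $C_c^\infty$. Let $\kappa_i$ be its dilation by a large factor $\Lambda$. With $g_\xi=\exp(\sqrt t\,\xi)$, put $p^\xi=p\circ g_\xi^{-1}$ and $p^{(i)}=\int p^\xi\,d\kappa_i(\xi)$, and define
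$$\phi_i=\ln p-\int\ln p^{(i)}\circ g_\xi\,d\kappa_i(\xi),$$
$$I_i(s)=\E\int p\,\phi_i=\E\iint p^\xi\ln\frac{p^\xi}{p^{(i)}}\,d\nu\,d\kappa_i(\xi).$$
By \eqref{gauss}, each $\phi_i$ grows at most quadratically, and we may differentiate under the integral signs. For $0\le i\le q$, the function $I_i$ is Lipschitz and
\begin{equation}\label{info}
I_i'(s)=\E\int\phi_i\,\dot p,\qquad\E\int\langle\nabla u,\nabla\phi_i\rangle\,p=0.
\end{equation}
For $i=0$, the second identity holds because $\E\big(\nabla p-p\nabla\bar p/\bar p\big)=0$. For $i\ge1$, the invariance of $u$ and $\nu$ turns the inner integral into
$$\iint\big\langle\nabla u,\nabla p^\xi-p^\xi\nabla p^{(i)}/p^{(i)}\big\rangle\,d\kappa_i\,d\nu=0.$$
The expression $|\nabla p|^3/p^2$ is convex in $p$. So \eqref{moments} and Jensen's inequality give
\begin{equation}\label{cubic}
\E\int|\nabla\ln\bar p|^3p\le Ct^{-3/2},\qquad\int|\nabla\phi_i|^3p\le Ct^{-3/2}\quad(i\ge1),
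\end{equation}
uniformly in $x$, $s$ and $\Lambda$.

Define $b_i$ by $1+\sum_{i\le j}b_i=a_j$ for $1\le j\le q$. Put $\phi=\phi_0+\sum b_i\phi_i$ and $I=I_0+\sum b_iI_i$. Apply \eqref{key} to $c\phi$, where $c>0$ is a constant. By \eqref{deficit}--\eqref{cubic}, as $t\to0$,
\begin{equation}\label{integrated}
c\big(I(\ell)-I(0)\big)\le\ell+C+\frac{c^2}2\int_0^\ell\E\Big(t\int|\nabla\phi|_\perp^2\,p\Big)ds+o(1).
\end{equation}

\emph{Step 3: the quadratic term.} We claim that
\begin{equation}\label{quad}
\limsup_{\Lambda\to\infty}\limsup_{t\to0}\int_0^\ell\E\Big(t\int|\nabla\phi|_\perp^2\,p\Big)ds\le\frac{\beta\ell}2.
\end{equation}
By \eqref{fisher} and \eqref{cubic}, the term $\ln\bar p$ contributes nothing in the limit. So we may replace $\phi$ by $\tilde\phi=\ln p+\sum b_i\phi_i$. The quantity $t\int|\nabla\tilde\phi|^2p$ is uniformly bounded. By Fatou's lemma it suffices to treat one point $y=\gamma_s\in Y^*$.

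Blow up at $y$ at scale $\sqrt t$, passing to a subsequence. The rescaled $u$ converges to a $1$-Lipschitz function on $\R^m$ with slope one along a line. Such a function is a Euclidean coordinate, say $z_1$. By invariance of $u$, the space $\tau\g$ is orthogonal to $\nabla z_1$. In particular $m\ge q+1$.

The rescaled $p$ converges to $\mathsf g(z)=(4\pi)^{-m/2}e^{-|z|^2/4}$. Let $\Pi_i$ be the orthogonal projection onto $\tau\g_i$. Let $\sigma_i$ be the density on $\tau\g_i$ of the convolution of $\tau_*\kappa_i$ with $(\Pi_i)_*(\mathsf g\,dz)$. Up to additive constants, $\tilde\phi$ converges locally uniformly to
$$\phi_\infty=-\tfrac14\langle Bz,z\rangle-\sum_ib_i\psi_i,$$
where
$$B=\op{Id}+\sum_ib_i\Pi_i,\qquad\psi_i(z)=\int\ln\sigma_i(\Pi_iz+\tau\xi)\,d\kappa_i(\xi).$$
By \eqref{gauss}, the rescaled gradients and Laplacians are locally bounded, so the convergence is strong in $W^{1,2}_{\rm loc}$. Thus the local weighted integrals of $|\nabla\tilde\phi|^2$ converge. Also $\langle\nabla u,\nabla\tilde\phi\rangle$ converges weakly, so the integrals of its square are lower semicontinuous. The tails are uniformly small by \eqref{gauss}, \eqref{moments}, \eqref{cubic} and H\"older's inequality. Therefore
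$$\limsup_{t\to0}\ t\int|\nabla\tilde\phi|_\perp^2\,p\le\int_{\R^m}\big(|\nabla\phi_\infty|^2-(\partial_1\phi_\infty)^2\big)\mathsf g\,dz.$$

By Jensen's inequality, $\int|\nabla\psi_i|^2\mathsf g\,dz$ is at most the Fisher information of $\sigma_i$. This is at most that of $\tau_*\kappa_i$, which is $O(\Lambda^{-2})$ with a constant depending only on $|\cdot|_y$. The matrix $B$ has eigenvalues $a_1,\dots,a_q$ on $\tau\g$ and is the identity on $(\tau\g)^\perp$. Since $\mathsf g$ has covariance $2\op{Id}$, the quadratic part of $\phi_\infty$ contributes $\frac12(\op{tr}B^2-1)=\beta/2$. This proves \eqref{quad}.

\emph{Step 4: the end values.}
We have $\rho_\ell(\gamma_\ell)=\rho_0(x)/\mathcal J_\ell(x)$. So \eqref{moments} and \eqref{fisher} give
$$\liminf_{t\to0}\big(I_0(\ell)-I_0(0)\big)\ge\E\Big(\ln\mathcal J_\ell(x)-\ln\frac{\theta(\gamma_\ell)}{\theta(x)}\Big)-C.$$
Let $i\ge1$ and $y\in\{\gamma_0,\gamma_\ell\}$. The blow-up shows that $\int p\,\phi_i$ tends to $-\int\sigma_i\ln\sigma_i\,dz$ plus a constant independent of $y$. The convergence is bounded on $E$, by \eqref{gauss} and \eqref{disp}. As $\Lambda\to\infty$, the Gaussian factor in $\sigma_i$ becomes negligible, and uniformly on $E$,
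$$-\int\sigma_i\ln\sigma_i\,dz=(\dim\g_i)\ln\Lambda+\sum_{j\ge i}\lambda_j(y)+\text{const}+o(1).$$
Since $\sum_ib_i\sum_{j\ge i}\lambda_j=\sum_ja_j\lambda_j-\omega$, the iterated lower limit of $I(\ell)-I(0)$ is at least the average of the left side of \eqref{jacineq}, minus $C$.

By \eqref{integrated} and \eqref{quad}, this limit is at most $(\ell+C)/c+c\beta\ell/4$. Take $c=2/\sqrt\beta$, or let $c\to\infty$ if $\beta=0$.
\end{proof}

\subsection{Counting orbits}
For $z\in Y^*$, let $\rho_z(g)$ be the distance from $e$ to $g\in G_0$ in the left invariant Riemannian metric defined by $|\cdot|_z$. Put $U_z=\{g\in G_0:d(gz,z)<1\}$. For $r\ge10$, put $\epsilon_r=e^{-C_0r}$, where $C_0=C_0(N)$ is large.

\begin{Def}
A point $z\in Y^*$ is \emph{$(L,r)$-good} if the following hold.

(G1) The numbers $\theta(z)/\nu(B_1(z))$, $e^{\omega(z)}|U_z|$ and $e^{\omega(z)}w(z)$ lie in $[L^{-1},L]$.

(G2) For all $y\in B_{r+1}(z)\cap Y^*$ outside a set of measure at most $\epsilon_r\nu(B_1(z))$, the ratios $\theta(y)/\theta(z)$ and $|\xi|_y/|\xi|_z$, $\xi\ne0$, lie in $[L^{-1},L]$.

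(G3) $\rho_z(g)\le L$ for all $g\in\mathbb T$ and for all $g\in G_0$ with $d(gz,z)\le r$.
\end{Def}

This notion is $G_0$-invariant. For fixed $r$, every point of $Y^*$ is $(L,r)$-good once $L$ is large.

If two $(L,r)$-good points are at distance at most $r$, then some point is non-exceptional in (G2) for both. So their norms agree up to a factor $L^2$. Applied to $z$ and $\exp(\xi)z$, this bounds $\op{Ad}_{\exp\xi}$ for $|\xi|_z\le1$. As $\op{ad}_\xi$ is a fixed polynomial in $\op{Ad}_{\exp\xi}$, we get
\begin{equation}\label{bracket}
|[\xi,\xi']|_z\le C(L)|\xi|_z|\xi'|_z.
\end{equation}
By the Baker-Campbell-Hausdorff (BCH) formula, each element in (G3) is therefore $\exp\xi$ for some $\xi$ with $|\xi|_z\le C(L)$.

Put $f(q)=\lfloor q^2/4\rfloor/q$ and $f(0)=0$. In this subsection and the next, $\eta\in[0,\sqrt N]$ is a number satisfying one of the following conditions:

(A) $\eta^2\ge m-q-1+q/4$;

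(B) $\eta^2\ge m-q-1+f(q)$, and $w(x)\le Lw(y)$ for all $x,y\in Y$.

\begin{Prop}\label{base}
Let $R\ge1$. Let $z$ and $z_1,z_2,\dots$ be $(L,10)$-good points, such that the images of the $z_\alpha$ in $\hat Y=Y/G_0$ are $1$-separated and lie within distance $R$ of the image of $z$. Then
$$Z:=\sum_\alpha W_\alpha\le C(L)Re^{\eta R},\qquad\text{where }W_\alpha=\exp\Big(\frac12\sum_i|\lambda_i(z_\alpha)-\lambda_i(z)|\Big).$$
\end{Prop}

\begin{proof}
At most $C$ of the orbits lie within distance $10$ of $z$, and they have $W_\alpha\le C(L)$. We discard them and assume that some orbit remains.

\emph{The quotient measure.} The group $G_0$ is unimodular and acts properly. So there is a measure $\hat\nu$ on $\hat Y$ with $\int F\,d\nu=\int_{\hat Y}\int_{G_0}F(gy)\,dg\,d\hat\nu$. An equivariant map has the same Jacobian for $\nu$ and for $\hat\nu$.

For an $(L,10)$-good point $y$, put $v(y)=\nu(B_1(y))/|U_y|$. By (G1), $v(y)$ and $\Theta(y)$ agree up to a factor $L^2$. Let $A_y\subset\hat B_3(y)$ be the set where $\ln\theta$ and all $\lambda_i$ differ from their values at $y$ by at most $\ln L$. If $x\in B_3(y)$, then $U_yx\subset B_4(y)$. If $x$ and $gx$ lie in $B_{1/2}(y)$, then $d(gy,y)<1$. Together with (G2), these facts give
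\begin{equation}\label{quot}
\hat\nu(\hat B_{1/2}(y))\ge\frac{v(y)}C,\quad\hat\nu(\hat B_3(y))\le Cv(y),\quad\hat\nu(\hat B_3(y)\setminus A_y)\le\epsilon_{10}v(y).
\end{equation}

\emph{The transport.} Let $\mu_0$ be $\hat\nu$ restricted to $\hat B_{1/2}(z)$ and normalized. Let $\mu_1$ be the combination of the corresponding measures on the disjoint balls $\hat B_{1/2}(z_\alpha)$, with coefficients $W_\alpha/Z$. Take an optimal coupling for the distance cost, and lift a Kantorovich potential to an invariant $1$-Lipschitz function $u$ on $Y$. Almost every coupled pair $(x,y)$ is joined by the projection of a ray of $u$, of length between $9$ and $R+1$. The maps $\Phi_s$ descend to $\hat Y$.

For $s\in(0,R]$, let $S_\alpha(s)$ be the set of $y\in\hat B_{1/2}(z_\alpha)$ whose ray extends backwards by at least $s+2$, and which satisfy $\Phi_{-1}y\in A_{z_\alpha}$ and $\Phi_{-1-s}y\in A_z$.

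By \eqref{mcp} and \eqref{quot}, the condition $\Phi_{-1}y\in A_{z_\alpha}$ fails with probability at most $C\epsilon_{10}$. The same holds for the condition $\Phi_{s'}x\in A_z$, for each $s'\in[1,2]$. Integrating in $s'$ gives $\int_0^R\sum_\alpha\mu_1(S_\alpha(s))\,ds\ge\frac12$. Fix $s$ such that $S_\alpha=S_\alpha(s)$ satisfy
\begin{equation}\label{mass}
\sum_\alpha\mu_1(S_\alpha)\ge\frac1{2R}.
\end{equation}
The sets $E_\alpha=\Phi_{-1-s}S_\alpha$ are essentially disjoint subsets of $A_z$.

\emph{The Jacobian bound.} Fix $\alpha$ and write $l_i=\lambda_i(z_\alpha)-\lambda_i(z)$. In case (A), take $a_i=\frac12$ if $l_i>0$ and $a_i=-\frac12$ otherwise. Then $\sum a_il_i=\ln W_\alpha$ and $\sum a_i^2=q/4$.

In case (B), let $j$ be the number of positive $l_i$. Take $a_i=1-j/q$ if $l_i>0$ and $a_i=-j/q$ otherwise. Then $\sum a_i^2=j(q-j)/q\le f(q)$, and
$$\sum a_il_i=\ln W_\alpha+\big(\tfrac12-\tfrac jq\big)\big(\omega(z_\alpha)-\omega(z)\big)\ge\ln W_\alpha-C(L)$$
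by (G1) and the bound on $w$. If $q=0$, there is nothing to choose.

In both cases Theorem \ref{jac} gives $W_\alpha\mathcal J_s\le C(L)e^{\eta R}v(z_\alpha)/v(z)$ a.e.\ on $E_\alpha$. Using \eqref{quot}, then \eqref{mcp} for $\Phi_{-1}$, and then this bound, we obtain
$$Z\mu_1(S_\alpha)\le CW_\alpha\frac{\hat\nu(S_\alpha)}{v(z_\alpha)}\le CW_\alpha\frac{\hat\nu(\Phi_sE_\alpha)}{v(z_\alpha)}\le C(L)e^{\eta R}\frac{\hat\nu(E_\alpha)}{v(z)}.$$
Sum over $\alpha$ and use \eqref{quot} and \eqref{mass}.
\end{proof}

\subsection{Counting along the orbits}
Let $T\ge12$ and $L'\ge L$. Let $\mathcal G$ be the set of points that are both $(L,10)$-good and $(L',3T)$-good. Call a point of $Y$ \emph{admissible} if its unit ball meets $\mathcal G$. A \emph{chain} is a sequence $x_0,\dots,x_J$ with $d(x_j,x_{j+1})\le T+2$.

\begin{Prop}\label{count}
Let $o\in Y$, $J\ge1$ and $0<\epsilon<\frac12$. Let $\mathcal E$ be a $1$-separated set of end points of chains $o=x_0,\dots,x_J$, each having at most $\epsilon J$ non-admissible terms. Then
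\begin{equation}\label{countineq}
\sum_{y\in\mathcal E}\Big(\frac{w(y)}{w(o)}\Big)^{1/2}\le C(L')\Big(C(L)\,T\,e^{(\eta+C\epsilon)T}\Big)^J.
\end{equation}
\end{Prop}

It is essential that $L'$, which will depend on $T$, enters only once.

\begin{proof}
Let $\mathcal C\subset\mathcal G$ be the preimage of a maximal $1$-separated subset of $\mathcal G/G_0$. Every admissible point is within distance $2$ of $\mathcal C$.

\emph{Boxes.} Let $\mathfrak n=\g/\g_{q'+1}$ be the Lie algebra of $G_0/\mathbb T$, with the quotient norms $|\cdot|_x$. For $x\in\mathcal C$, choose an orthonormal basis $e_1^x,\dots,e_{q'}^x$ of $\mathfrak n$ with $e_i^x$ in the image of $\g_i$. For a large number $A=A(L',N)$, put
$$\Big\|\sum s_ie_i^x\Big\|_x=\max_iA^{-3^i}|s_i|.$$
Since $[\g_i,\g_j]\subset\g_{\max(i,j)+1}$, \eqref{bracket} gives
\begin{equation}\label{small}
\|[\xi,\xi']\|_x\le C(L)A^{-1}\|\xi\|_x\|\xi'\|_x.
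\end{equation}
Let $Q_x\subset G_0$ be the preimage of $\exp\{\|\xi\|_x\le1\}$. We call $Q_xx$ the \emph{box} centered at $x$, and give it the \emph{weight} $e^{-\omega(x)/2}$. By (G1), this weight agrees with $w(x)^{1/2}$ up to a factor $L^{1/2}$.

Since $Q_{gx}=gQ_xg^{-1}$, a $G_0$-translate of a box is a box of the same weight. By (G3) and \eqref{disp}, boxes have diameter at most $C(L')$, and $U_x\subset Q_x$. Hence $\mathcal C\cap B_1(x)\subset Q_xx$.

\emph{Short steps.} We claim that the points of $\mathcal C$ within distance $T+6$ of $Q_xx$ are covered by boxes of total weight at most $C(L)Te^{\eta T}e^{-\omega(x)/2}$.

Choose one point $y_\alpha\in\bar B_{T+6}(x)$ in each orbit in $\mathcal C$ that meets this ball. The points in question have the form $gg'y_\alpha$, with $g\in Q_x$ and $d(g'y_\alpha,y_\alpha)\le2T+12\le3T$. Fix $y=y_\alpha$ and put $l_i=\lambda_i(y)-\lambda_i(x)$. The norms at $x$ and $y$ agree up to a factor $L'^2$, so
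$$e_i^x=\pm e^{l_i}e_i^y+\sum_{j>i}c_{ij}e_j^y,\qquad|l_i|+|c_{ij}|\le C(L').$$
By (G3), the logarithm of $g'$ in $\mathfrak n$ has $\|\cdot\|_y$-norm at most $C(L')/A$. Use coordinates with respect to the basis $A^{3^i}e_i^y$. For large $A$, \eqref{small} and the BCH formula show that the $i$-th coordinate of $\log(gg')$ has absolute value at most $e^{l_i}+1$.

This rectangle is covered by at most $C\prod_i\max(1,e^{l_i})$ cubes $\{\|\xi-\zeta\|_y\le\frac12\}$ centered in it. By \eqref{small} again, the exponential of each cube lies in $\exp(\zeta)Q_y$. The corresponding boxes have total weight at most
$$C\exp\Big(\sum_{i=1}^q\max(l_i,0)-\frac{\omega(y)}2\Big)=C\exp\Big(\frac12\sum_{i=1}^q|l_i|\Big)e^{-\omega(x)/2}.$$
Summing over $\alpha$ by Proposition \ref{base} proves the claim.

\emph{Long steps.} We claim that for every $r\ge1$, the points of $\mathcal C$ within distance $r$ of $Q_xx$ are covered by boxes of total weight at most $C(L)e^{Cr}e^{-\omega(x)/2}$.

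Let $y$ range over a maximal $1$-separated subset of $\mathcal C\cap\bar B_r(x)$. There are at most $e^{Cr}$ such points, and the sets $Q_xQ_yy$ cover the points in question.

Let $\xi\in\g$ with $|\xi|_x=1$. By \eqref{disp}, the points $\exp(s\xi)y$, $0\le s\le1$, lie in $\bar B_{r+1}(x)$. By the pigeonhole principle, $\exp(s\xi)\in U_y$ for some $s\ge e^{-Cr}$. By (G3), $\exp(s\xi)=\exp\xi'$ with $|\xi'|_y\le C(L)$. The exponential map of $G_0/\mathbb T$ is injective, so $|\cdot|_y\le C(L)e^{Cr}|\cdot|_x$ on $\mathfrak n$.

The change of basis from $(e_i^x)$ to $(e_i^y)$ is triangular, and the factors $A^{3^i}$ only shrink its off-diagonal entries. Thus also $\|\cdot\|_y\le C(L)e^{Cr}\|\cdot\|_x$. By \eqref{small}, the bracket has norm at most one for $\|\cdot\|_y$. So the BCH formula is a polynomial of bounded degree with bounded coefficients. It follows that $Q_xQ_y$ is covered by $C(L)e^{Cr}$ left translates of $Q_y$. Finally, $e^{-\omega(y)/2}\le C(L)e^{Cr}e^{-\omega(x)/2}$ by (G1) and \eqref{w}. This proves the claim.

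\emph{Conclusion.} Fix the set of admissible indices, at the cost of a factor $2^{J+1}$. Replace each admissible term of a chain by a point of $\mathcal C$ within distance $2$.

The first of these points is within distance $2\epsilon JT+2$ of $o$. By \eqref{w}, its possible positions are covered by boxes of total weight at most $C(L)e^{C\epsilon JT}w(o)^{1/2}$. Now pass from each admissible index to the next. Use a short step if they are consecutive, and a long step otherwise. The long steps have total length at most $C\epsilon JT$. So the possible positions of the last of these points are covered by boxes of total weight at most $\big(C(L)Te^{(\eta+C\epsilon)T}\big)^Jw(o)^{1/2}$.

The end point of the chain lies within distance $C(L')+2\epsilon JT$ of the center $x$ of one of these boxes. By \eqref{w}, the sum of $w^{1/2}$ over a $1$-separated set of such points is at most $C(L')e^{C\epsilon JT}e^{-\omega(x)/2}$. This proves \eqref{countineq}.
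\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{noncollapse}}

\begin{Lem}\label{meas}
For fixed $L$ and $r$, the proportion of $(L,r)$-good points in $B_1(y)$ is a universally measurable function of $(Y,G,y)\in\mathcal M$.
\end{Lem}

\begin{proof}
Marking finitely many additional points of $Y$ and elements of $G$ gives $\sigma$-compact metrizable spaces over $\mathcal M$. Both $\nu$ and the Haar measure vary continuously up to normalization. So integration over a marked point or element preserves Borel measurability and universal measurability. The supremum of a Borel function over a marked element is universally measurable. For these facts see \cite[Chapter 7]{BeS}.

Since $Y^*$ has full measure, it suffices to express the quantities in (G1)--(G3), at points of $Y^*$, by these operations and countable limits. This is clear for $\theta$. Let $V_j\subset G$ consist of the elements moving every point of $\bar B_j(z)$ by at most $1/j$. Then
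$$\rho_z(g)=\lim_{j\to\infty}\ \inf_l\ \min\Big\{\sum_{a=1}^ld(g_az,z):g=g_1\cdots g_l,\ g_a\in V_j\Big\},$$
and the right side is $+\infty$ exactly when $g\notin G_0$. The minimum is lower semicontinuous. So $\rho_z(g)$ and the condition $g\in G_0$ are Borel. So is the condition $g\in\mathbb T$, which says that $g\in G_0$ and $\sup_ld(g^lz,z)<\infty$. This treats (G3).

The asymptotic formula $|\{\rho_z<s\}|\sim e^{-\omega(z)}\mathcal L^q(B_s(0))$, $s\to0$, determines $q$ and the numbers $e^{\omega(z)}|U_z|$ and $e^{\omega(z)}w(z)$. Finally,
$$\sup_{\xi\ne0}\frac{|\xi|_y}{|\xi|_z}=\lim_{j\to\infty}\ \sup_{g\in V_j\setminus\{e\}}\frac{d(gy,y)}{d(gz,z)},$$
and likewise with $y$ and $z$ exchanged. This treats (G1) and (G2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Pass to a subsequence along which $h(X_i)$ tends to its upper limit $h$. Let $Y_i$ be the universal cover of $X_i$, with deck group $\Gamma_i$. Put $\eta^2=k-1+\frac{n-k}4$, or $\eta^2=k-1+f(n-k)$ if the diameters are bounded. We must show that $h\le\eta$.

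\emph{A random geodesic.} Choose a maximal $1$-separated set $\mathcal N_i\subset Y_i$ and a point $o_i\in\mathcal N_i$. Choose an integer $R_i\ge i(1+\op{diam}X_i)$ such that
$$\ln\#(\mathcal N_i\cap B_{R_i}(o_i))\ge\big(h(X_i)-1/i\big)R_i.$$
Pick a point of $\mathcal N_i\cap B_{R_i}(o_i)$ uniformly at random. Travel to it from $o_i$ along a fixed unit speed geodesic, and then stay there. Let $x_j\in\mathcal N_i$ be a nearest point to the position at time $j$, so that $d(x_j,x_{j'})\le|j-j'|+2$. Let $\iota$ be independent of this choice and uniform in $\{0,\dots,R_i-1\}$.

Write $\mathsf H$ for Shannon entropy, and fix an integer $S\ge1$. For $0\le a<S$, the chain rule gives
$$\mathsf H(x_{R_i})\le\mathsf H(x_a)+\sum_{0\le j<R_i,\ j\equiv a\ ({\rm mod}\ S)}\mathsf H(x_{j+S}\mid x_j),$$
and $\mathsf H(x_a)\le CS$. Sum over $a$ and divide by $R_i$. As $i\to\infty$,
\begin{equation}\label{lower}
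\mathsf H(x_{\iota+S}\mid\iota,x_\iota)\ge Sh-o(1).
\end{equation}
The laws of $x_\iota$ and $x_{\iota+j}$ differ by at most $j/R_i$ in total variation. By \eqref{osc} and the choice of $R_i$,
\begin{equation}\label{drift}
\E\ln\frac{w(x_{\iota+S})}{w(x_\iota)}=o(1).
\end{equation}

\emph{Choice of constants.} Let $\mathbb P_i$ be the law of $(Y_i,\Gamma_i,x_\iota)$ in $\mathcal M$. After passing to a subsequence, $\mathbb P_i$ converges weakly to some $\mathbb P$. Every $(Y,G,y)$ in the support of $\mathbb P$ is a subsequential limit of the $(Y_i,\Gamma_i)$, with suitable base points. So $m\le n$, and $m-q\le k$ by Lemma \ref{orbit}. Hence
$$m-q-1+\frac q4=\frac34(m-q)+\frac m4-1\le k-1+\frac{n-k}4.$$
Likewise $m-q+f(q)\le k+f(n-k)$, because $f(q)$ and $q-f(q)$ are non-decreasing. Thus (A) holds in the general case. In the case of bounded diameters, (B) holds for all sufficiently large $L$, by \eqref{osc}.

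Fix $0<\epsilon<\frac12$. By Lemma \ref{meas}, we can choose such an $L$ so that, with probability greater than $1-\epsilon^2/2$, more than half of $B_1(y)$ is $(L,10)$-good. Next fix an integer $T\ge12$, and choose $L'\ge L$ in the same way for $(L',3T)$-good points. By inner regularity, there is a compact set $\mathcal K\subset\op{supp}\mathbb P$, with $\mathbb P(\mathcal K)>1-\epsilon^2$, whose elements have admissible base points. Finally fix $J\ge1$, and put $S=JT$.

\emph{Passing back to $Y_i$.} We claim that $\mathcal K$ has an open neighborhood $\mathcal U$ with the following property. After its right side is multiplied by a constant $C$, \eqref{countineq} holds on every $(Y,G)$ in $\mathcal M$, for chains with at most $\epsilon J$ terms $x$ such that $(Y,G,x)\notin\mathcal U$.

Otherwise, take counterexamples for a sequence of neighborhoods shrinking to $\mathcal K$. Each consists of at most $e^{CS}$ chains, so a subsequence converges together with its chains. The limit chains have $1$-separated end points, and all but at most $\epsilon J$ of their terms lie in $\mathcal K$. The ratios of $w$ pass to the limit up to a factor $C$. This contradicts Proposition \ref{count}.

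Let $\Sigma\ge1$ denote the bound just obtained. For large $i$ we have $\mathbb P_i(\mathcal U)>1-\epsilon^2$. Let $\mathcal B$ be the event that more than $\epsilon J$ terms of the chain $x_\iota,x_{\iota+T},\dots,x_{\iota+S}$ lie outside $\mathcal U$. By Markov's inequality, its probability is at most $3\epsilon$ for large $i$.

For a random variable $x$ with values in a finite set $\mathcal E$, and a positive function $W$, Jensen's inequality gives $\mathsf H(x)+\E\ln W(x)\le\ln\sum_{\mathcal E}W$. Apply this to $x_{\iota+S}$ with $W=(w/w(x_\iota))^{1/2}$, conditionally on $\iota$, on $x_\iota$, and on whether $\mathcal B$ occurs. Off $\mathcal B$, the sum is at most $\Sigma$. On $\mathcal B$, it is at most $e^{CS}$ by \eqref{w}. Conditioning on the occurrence of $\mathcal B$ lowers the entropy by at most $\ln2$. With \eqref{lower} and \eqref{drift}, letting $i\to\infty$ gives
$$Sh\le\ln2+\ln\Sigma+C\epsilon S.$$
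Therefore
$$h\le\eta+C\epsilon+\frac{\ln(C(L)T)}T+\frac{C(L')}{JT}.$$
Here $L$ does not depend on $T$ or $J$, and $L'$ does not depend on $J$. Let $J\to\infty$, then $T\to\infty$, and then $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noncollapse}]
Suppose that the volume bound in (1) or (2) fails. Then there are manifolds $M_i$ satisfying the corresponding hypotheses with $\sup_x\op{vol}B_1(x)\to0$. By Cheeger-Colding \cite{CC}, every pointed limit has dimension at most $n-1$. Apply Theorem \ref{main} with $K=k=n-1$. It bounds $\limsup h(M_i)^2$ by $(n-1)(n-\frac74)$, and by $(n-1)(n-2)$ if the diameters are bounded. In both cases this is a contradiction.

The last assertion of (1) follows from $\sqrt{(n-1)(n-\frac74)}<n-\frac{11}8$. The last assertion of (2) follows from Example \ref{product}.
\end{proof}

\end{document}
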